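\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{\bfseries Theorem}[section]
\newtheorem{lem}[thm]{\bfseries Lemma}
\newtheorem{prop}[thm]{\bfseries Proposition}
\newtheorem{cor}[thm]{\bfseries Corollary}
\numberwithin{equation}{section}
\newenvironment{proof}{\medskip\noindent{\scshape Proof:}}{\quad $\Box$\medskip}

\begin{document}

\begin{center}
{\bfseries\LARGE Maximum Cliques of Disk Graphs\\[1mm] in Randomized Polynomial Time:\\[2mm] Euclidean and Hyperbolic}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bfseries Abstract:}
Disk graphs include the standard two-dimensional geometric models of networks. Even random instances of these models have superpolynomially many maximal cliques, so a largest clique cannot be found efficiently by listing them. For disks of equal radii, Clark, Colbourn and Johnson gave a polynomial-time algorithm in 1990. For arbitrary radii the complexity has remained open. We show that a maximum clique among $n$ given disks of arbitrary radii, in the Euclidean or the hyperbolic plane, can be found in randomized polynomial time. In particular, the problem is not NP-hard unless $\mathrm{NP}=\mathrm{RP}$. We write it as a weighted 2-SAT problem drawn on a sphere, in which negation is the antipodal map. For every such problem we construct a random guess that, with constant probability, agrees with an optimal solution and shrinks the gap to the linear programming bound by a constant factor.
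\end{quote}

\section{Introduction}
\subsection{Background}
A \emph{disk graph} has a closed disk for each vertex, and two vertices are adjacent when their disks intersect. Two-dimensional random geometric graphs are disk graphs. So are hyperbolic random graphs, because a hyperbolic disk is a Euclidean disk in the Poincar\'e model. Yamaji \cite{yamaji} showed that the former, with a constant connection distance, have $\exp(\Omega(n^{1/3}))$ maximal cliques with high probability, and that the latter have $\exp(n^{\Omega(1)})$ in the scale-free range. Bl\"asius, Katzmann and Stegehuis \cite{bks} found similar growth in other scale-free models. An efficient search for large cliques must therefore avoid looking at most of the maximal ones.

This is possible when all radii are equal. Clark, Colbourn and Johnson \cite{ccj} guess the two farthest centers of the clique, after which the problem becomes bipartite matching; see \cite{fonseca} for the current running times. Lenses serve the same purpose in hyperbolic random graphs \cite{bfk,oh}. The argument fails for unequal radii, which leaves the question: \textbf{can a maximum clique of an arbitrary disk graph be found in polynomial time?}

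The question was posed explicitly by Fishkin \cite{fishkin} and by Amb\"uhl and Wagner \cite{aw}, and it is listed as open in recent work \cite{gao}. Bonamy et al.\ \cite{bonamy} proved that the complement of a disk graph has no two disjoint odd cycles without an edge between them. They deduced a randomized $(1-\epsilon)$-approximation in time $2^{\tilde O(1/\epsilon^3)}n^{O(1)}$ and an exact algorithm with running time $2^{\tilde O(n^{2/3})}$. Keil and Mondal \cite{km} solved the case of $k$ distinct radii in time $O^*(n^{2k})$. In contrast, the problem is NP-hard for ellipses and triangles \cite{aw} and for rays \cite{rays}.

\subsection{Our Main Results and Contributions}
We answer the question positively, allowing randomization. A Euclidean disk is given by its center and its squared radius. A hyperbolic disk is given by its center in the Poincar\'e model and the hyperbolic cosine of its radius. These numbers are rational, and all radii are positive.

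\begin{thm}[Main 1]\label{main1}
There is a randomized polynomial-time algorithm that, given $n$ disks in the Euclidean or the hyperbolic plane, returns a clique of their intersection graph which is maximum with probability at least $1-2^{-n}$. If the disks have positive integer weights of total $W$, the same holds for a clique of maximum weight, in time polynomial in the input length and $W$.
\end{thm}

We derive this from a theorem on weighted 2-SAT. In an \emph{antipodal system}, the literals are placed at the vertices of a centrally symmetric graph drawn on the sphere. Opposite literals are at antipodal vertices, implications follow the edges, and any two literals at one vertex are related by an implication. Section~\ref{sec:def} has the precise definition.

\begin{thm}[Main 2]\label{main2}
There is a randomized algorithm that, given a satisfiable antipodal system, returns a solution which has maximum weight with probability at least $1/2$. Its running time is polynomial in the size of the system and in the sum of the absolute values of the weights.
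\end{thm}

\begin{cor}\label{cor:list}
For $n$ given disks, the following can be done with probability at least $1-2^{-n}$.
\begin{itemize}
\item[(a)] For arbitrary positive rational weights, find a clique of at least $1-\epsilon$ times the maximum weight, in time polynomial in the input length and $1/\epsilon$.
\item[(b)] For a given $k$, list all cliques with at least $k$ vertices with polynomial delay.
\end{itemize}
\end{cor}

The exponents in these running times are absolute constants, but they are enormous, and the algorithm is not practical. Unlike the algorithms of \cite{bonamy}, it needs the disks and not only their graph.

Besides linear programming, the max-flow min-cut theorem and the tractability of 2-SAT, we use two known results. The first is the fact that two non-contractible closed curves in the projective plane intersect.

\begin{thm}[Folklore]\label{borsuk}
Consider two closed curves on the sphere, each consisting of a curve from a point to its antipode followed by the antipodal image of that curve. Then they intersect.
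\end{thm}

\begin{thm}[Picard \cite{picard}; Gale \cite{gale}]\label{closure}
Let a digraph have rational vertex weights $w$, and call a vertex set closed if no arc leaves it.
\begin{itemize}
\item[(a)] Among the closed sets of maximum weight, one contains all the others. It can be found in polynomial time.
\item[(b)] If the total weight is $0$ and no closed set has positive weight, then there is a nonnegative function on the arcs whose outflow minus inflow at every vertex $v$ is $w(v)$.
\end{itemize}
\end{thm}

Several ideas in the proof have earlier sources. The relaxation and its persistency go back to Nemhauser and Trotter \cite{nt}; see \cite{hmnt} for 2-SAT. Moving the weights from vertices to edges after this reduction is the starting point of Conforti et al.\ \cite{conforti} for stable sets on surfaces. Our Proposition~\ref{loopsmeet} is a form of the odd cycle theorem of Bonamy et al.\ \cite{bonamy}, who used centrally symmetric curves on the sphere to treat unit balls. The rounding in Lemma~\ref{packing} is ball growing in the spirit of \cite{gvy}. Measuring progress by the gap to a linear program is familiar from parameterized algorithms \cite{lnrrs}, where a guess lowers the gap by an additive constant. Our main contribution is a guess that lowers it by a constant \emph{factor}.

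\subsection{Proof Sketch}
Let $\Delta$ be the gap between the relaxation and the optimum. Suppose that we can fix some literals so that, with constant probability, an optimal solution survives and $\Delta$ drops by a constant factor. After $O(\log W)$ successful rounds the gap is zero, and all rounds succeed with probability $W^{-O(1)}$.

To find such a guess, we pack centrally symmetric closed walks of literals, called loops, with total mass proportional to $\Delta$ (Lemma~\ref{packing}). The truth value in an optimal solution changes only $O(1)$ times along a random loop, so a random short piece of it is usually all true or all false. Moreover, fixing one literal on a constant fraction of the loops gives the desired drop. Any two loops cross. If pieces with the same truth value cross often, we sample one piece and guess its value, and the implications at the crossings fix a literal on many loops (Lemma~\ref{sample}).

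In the remaining case, true pieces cross false pieces, while pieces with the same value rarely cross. Planarity then arranges many pieces as the rows and columns of a grid (Lemma~\ref{frames}). Cutting the grid into $K\times K$ cells divides the masses of rows and columns by about $K$, but divides the cost of the optimal solution by $K^2$. Hence in some cell nearly all rows are false and nearly all columns are true, or conversely. This knowledge is only approximate, whereas a guess has to be exactly right. We close the difference in Section~\ref{sec:polar}. Upward and downward deviations of the optimum from a computable reference cannot cross, so one of the two kinds is confined. A minimum cut then gives a small known set that contains all the confined deviations.

\subsection{Organization of the Paper}
Section 2 introduces antipodal systems, encodes disks by them and packs the loops. Section 3 constructs the guess and proves the main theorems. Section 4 lists open problems.

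\section{Antipodal Systems}
\subsection{Definitions}\label{sec:def}
Let $H$ be a finite simple graph drawn without crossings on the unit sphere, such that the drawing is invariant under $\xi\mapsto-\xi$. Its vertices are called \emph{sites}, and its embedding is part of the input. An \emph{antipodal system} on $H$ is a digraph on a finite set $\Lambda$ of \emph{literals}. Each literal $\ell$ has a site, an integer weight $w(\ell)$ and a negation $\neg\ell$, with $\neg\neg\ell=\ell$. The negation lies at the antipodal site and has weight $-w(\ell)$. We require:
\begin{itemize}
\item[(A1)] If $e=(\ell\to\ell')$ is an arc, then so is $\neg e:=(\neg\ell'\to\neg\ell)$.
\item[(A2)] The ends of an arc lie at equal or adjacent sites.
\item[(A3)] Any two distinct literals at the same site are joined by an arc in some direction.
\end{itemize}

For $X\subseteq\Lambda$, let $\partial X$ be the set of arcs entering $X$, and let $X^*:=\Lambda\setminus\neg X$. The set $X$ is \emph{closed} if no arc leaves it, and \emph{consistent} if $X\cap\neg X=\emptyset$. If $X$ is closed, then so is $X^*$, and $w(X^*)=w(X)$. We say that $X$ \emph{decides} $\ell$ if it contains exactly one of $\ell$ and $\neg\ell$. A \emph{solution} is a closed set that decides every literal, and it is \emph{optimal} if it has maximum weight. We only consider systems that have a solution. The \emph{gap} is the nonnegative integer
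\[
\Delta:=\max_{X\text{ closed}}w(X)-\max_{S\text{ solution}}w(S).
\]
The system is \emph{reduced} if no closed set has positive weight. Its optimal solutions then have weight $-\Delta$.

A \emph{walk} follows arcs in either direction, and may consist of a single literal. Two walks \emph{meet} if they visit a common site. A \emph{loop} is a walk from some $\ell$ to $\neg\ell$, followed by the negation of that walk. By (A2) a loop traces a closed curve in $H$, so Theorem~\ref{borsuk} gives the following.

\begin{prop}\label{loopsmeet}
Any two loops meet.
\end{prop}

To \emph{fix} a closed consistent set $Y$ means to delete the literals of $Y\cup\neg Y$. Conditions (A1)--(A3) are preserved.

\begin{prop}\label{fix}
(a) After $Y$ is fixed, $X\mapsto X\cup Y$ is a bijection from the closed sets of the new system to the old closed sets between $Y$ and $Y^*$. It maps the new solutions onto the old solutions containing $Y$, and such solutions exist.

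(b) In polynomial time, we can find a closed subset $Y$ of an optimal solution such that fixing $Y$ gives a reduced system with the same gap.
\end{prop}
\begin{proof}
(a) No arc leaves $Y$ and, by (A1), no arc enters $\neg Y$. This gives the bijection. If $S$ is any solution, then $S':=(S\cup Y)\cap Y^*$ is a solution containing $Y$.

(b) Let $X$ be a closed set of maximum weight. Since $w(X\cap X^*)+w(X\cup X^*)=2w(X)$, the closed consistent set $Y:=X\cap X^*$ also has maximum weight. With $S'$ as above, $w(S')-w(S)=2(w(Y)-w(Y\cap S))\ge0$. So both maxima in the definition of the gap are attained between $Y$ and $Y^*$, and the first is attained at $Y$.
\end{proof}

\subsection{Disks as Antipodal Systems}
\begin{lem}\label{disks}
Given Euclidean or hyperbolic disks with positive integer weights of total $W$, we can construct in polynomial time a satisfiable antipodal system with $\sum_\ell|w(\ell)|=2W$. Every solution yields a clique, and every optimal solution yields a clique of maximum weight.
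\end{lem}
\begin{proof}
The hyperbolic disk with center $a$ and radius $r$ is
\[
\{x:\ 2|x-a|^2\le(\cosh r-1)(1-|a|^2)(1-|x|^2)\},
\]
which is a Euclidean disk with rational center and rational squared radius. So we consider Euclidean disks $D_1,\dots,D_n$. We merge identical disks and add their weights.

Map the plane to the sphere by $\xi=(2x_1,2x_2,|x|^2-1)/(|x|^2+1)$. If $D_i$ has center $a$ and radius $r$, then $(r^2-|x-a|^2)/(|x|^2+1)$ is an affine function $p_i(\xi)$ with rational coefficients. It is nonnegative exactly on the image of $D_i$, and it equals $-1$ at the north pole.

Call an affine function $p(\xi)=t+u\cdot\xi$ \emph{proper} if it takes both signs on the sphere. We identify positive multiples. The site of $p$ is $u/|u|$ and its negation is $-p$. Write $p\prec q$ if $p(\xi)\ge0$ implies $q(\xi)>0$ on the sphere. This relation is transitive, and $p\prec q$ is equivalent to $-q\prec-p$. Distinct proper functions with the same site are comparable. Also,
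\begin{equation}\label{disjoint}
D_i\cap D_j=\emptyset\iff p_i\prec-p_j.
\end{equation}

For each ordered pair of disjoint disks, put $p_{ij}^s:=(1-s)p_i-sp_j$ for $0\le s\le1$. This function is proper, since it is positive inside $D_i$ and negative inside $D_j$. For $s<s'$ we have $p_{ij}^s\prec p_{ij}^{s'}$. Indeed, if $p_{ij}^s(\xi)\ge0\ge p_{ij}^{s'}(\xi)$, then linearity in $s$ gives $p_i(\xi)\ge0\ge-p_j(\xi)$, contrary to (\ref{disjoint}). As $s$ grows, the site of $p_{ij}^s$ is either constant or moves injectively along a great circle through an angle less than $\pi$.

Let $H$ be the overlay of these curves. Its vertices are the sites of all $\pm p_i$ and the common points of curves that lie on different great circles. The literals are the functions $\pm p_i$ and, for each nonconstant curve, the functions $p_{ij}^s$ whose site is a vertex of $H$. For each pair $(i,j)$, we join the consecutive literals of the form $p_{ij}^s$. We also join any two literals at the same site. All arcs are directed according to $\prec$. Since $-p_{ij}^s=p_{ji}^{1-s}$, the construction is centrally symmetric, and (A1)--(A3) hold. There are polynomially many sites and literals, and they are found by rational linear algebra in fixed dimension. Give $p_i$ the weight of $D_i$, give $-p_i$ the opposite weight, and give all other literals weight $0$. The values at the north pole show that $p_i\ne-p_j$ for all $i,j$.

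The literals with $(t,u)$ lexicographically positive form a solution. To see this, let $p\prec q$, where $p$ has a nonnegative constant term. Then $q$ is positive on a closed hemisphere, so its constant term is positive.

For a solution $S$, the set $J:=\{i:p_i\in S\}$ is a clique, because disjoint disks give a directed path from $p_i$ to $-p_j$. Moreover, $w(S)=2w(J)-W$. Conversely, let $J$ be a clique, and let $Y$ be the set of literals reachable from $\{p_i:i\in J\}$. If $Y$ were inconsistent, then (A1) would give a directed path from $p_i$ to $-p_j$ for some $i,j\in J$, contrary to (\ref{disjoint}). By Proposition~\ref{fix}(a), $Y$ lies in a solution, and the clique of that solution contains $J$.
\end{proof}

\subsection{Packing of Loops}
The next lemma shows that loops account for a constant fraction of the gap.

\begin{lem}\label{packing}
Given a reduced system with gap $\Delta>0$, we can compute in polynomial time a number $\tau\ge\Delta/460$, capacities $c(e)=c(\neg e)\ge0$ on the arcs, and a probability distribution $\pi$ on polynomially many loops, such that:
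\begin{itemize}
\item[(i)] the outflow minus the inflow of $c$ at each literal $\ell$ is $2w(\ell)/\tau$;
\item[(ii)] a loop sampled from $\pi$ traverses each arc $e$ at most $c(e)$ times in expectation.
\end{itemize}
\end{lem}
\begin{proof}
Consider the following linear program. Its variables are a function $f\ge0$ on the arcs with outflow minus inflow equal to $w$, and masses $x_P\ge0$ on the undirected paths $P$ that join a literal to its negation. We maximize $\tau=\sum_Px_P$ subject to $\sum_{P\ni e}x_P\le f(e)$ for every arc $e$.

The program is feasible by Theorem~\ref{closure}(b). For closed $X$ we have $f(\partial X)=-w(X)$. Every path $P$ uses an arc entering any given solution, so $\tau\le\Delta$. The program is a multicommodity flow problem with one commodity per literal. Hence we can compute an optimum that uses polynomially many paths. Once we know that $\tau\ge\Delta/460$, we put $c(e):=(f(e)+f(\neg e))/\tau$, and we let $\pi$ choose the loop formed by $P$ and $\neg P$ with probability $x_P/\tau$. Then (i) and (ii) hold.

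By duality, there is $z:\Lambda\to\mathbb R$ with $-\sum_\ell w(\ell)z(\ell)=\tau$ such that the lengths $y(\ell\to\ell'):=z(\ell')-z(\ell)$ are nonnegative and every path $P$ has length at least $1$. Replacing $z(\ell)$ by $(z(\ell)-z(\neg\ell))/2$ preserves these properties, so assume $z(\neg\ell)=-z(\ell)$. Note that $\sum_ef(e)y(e)=\tau$. It suffices to construct a random solution $S$ with $\Pr[e\in\partial S]\le460\,y(e)$, because then $\Delta\le\mathbb E f(\partial S)\le460\tau$. We build $S$ by fixing sets one after another, each restricted to the literals still present.

First fix $\{\ell:z(\ell)>\theta\}$, where $\theta$ is uniform in $[0,1/10]$. This set is closed and consistent. The remaining literals lie in $\Lambda_1:=\{\ell:|z(\ell)|\le1/10\}$. Let $d$ be the undirected distance in the subgraph induced by $\Lambda_1$, and put $L:=\min_{\ell\in\Lambda_1} d(\ell,\neg\ell)\ge1$.

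If $L$ is finite, let $P_0$ be a path attaining it. Choose at most $11$ literals $a$ on $P_0$ so that every literal of $P_0$ is within distance $L/10$ of one of them. Take $r$ uniform in $[0.4L,0.5L)$, and fix in turn the sets
\[
Y_a:=\{\ell\in\Lambda_1:g_a(\ell)\le r\},\qquad g_a(\ell):=d(a,\ell)-z(\ell).
\]
Along an arc $e$ inside $\Lambda_1$, the function $g_a$ does not increase, and it drops by at most $2y(e)$. Thus $Y_a$ is closed in $\Lambda_1$. It is consistent, since $g_a(\ell)+g_a(\neg\ell)\ge L>2r$. By (A3), a literal $\ell\in\Lambda_1$ at a site of $P_0$ is within distance $1/5$ of $P_0$. Hence $g_a(\ell)\le L/10+1/5+1/10\le r$ for some $a$. So no literal remains at a site of $P_0$ or $\neg P_0$.

By Proposition~\ref{loopsmeet}, no loop remains, and this is also true if $L$ is infinite. Therefore negation pairs up the remaining connected components. We complete $S$ by fixing one component from each pair.

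An arc $e$ enters $S$ only if some step before the last separates its ends by the fixed set or by its negation, while both ends are present. This has probability at most $2\cdot10\,y(e)+11\cdot2\cdot20\,y(e)=460\,y(e)$.
\end{proof}

\section{Guesses That Shrink the Gap}
\subsection{Definitions}
Until Section~\ref{sec:alg}, we consider a reduced system with $\Delta>0$, the objects $\tau,c,\pi$ of Lemma~\ref{packing}, and one optimal solution $S$. No computation below uses $S$. A walk is \emph{true} if all its literals are in $S$, \emph{false} if none is, and \emph{pure} if it is true or false. For a closed set $X$, put
\[
\kappa(X):=c(\partial X)=-2w(X)/\tau .
\]
Then $\kappa(X^*)=\kappa(X)$ and $\kappa(S)=2\Delta/\tau\le920$.

A \emph{guess} is a set $F$ of literals. It is \emph{correct} if $F\subseteq S$. Its \emph{strength} is the minimum of $\kappa(X)$ over the closed sets $X$ that contain $F$ and are disjoint from $\neg F$. By (A1), each such $X$ decides every literal reachable from $F$.

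\begin{prop}\label{progress}
Let $F$ be a correct guess of strength at least $\eta$. If we fix the set of literals reachable from $F$, then $S$ survives and the gap becomes at most $(1-\eta/920)\Delta$.
\end{prop}
\begin{proof}
The fixed set lies in $S$. By Proposition~\ref{fix}(a), the new gap is at most $\Delta-\tau\eta/2$.
\end{proof}

A \emph{family} is a finite collection of walks with nonnegative masses, repetitions being allowed. For families $\alpha$ and $\beta$, let $I(\alpha,\beta)$ be the product mass of the pairs in $\alpha\times\beta$ that meet. A family is \emph{anchored} if its total mass is at most $1$ and, for every closed $X$, its walks that contain a literal decided by $X$ have mass at most $\kappa(X)$.

A family is \emph{drawn from $\pi$} if it has at most one walk for each loop $C$, and this walk uses only literals and arcs of $C$ and has mass at most $\pi(C)$. For such a family and any set $A$ of arcs, Lemma~\ref{packing}(ii) gives
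\begin{equation}\label{load}
\text{mass of the walks whose loop uses an arc of }A\ \le\ c(A).
\end{equation}
A loop contains the negation of each of its literals. So if a closed set $X$ decides one of them, the loop uses an arc of $\partial X$. It follows that families drawn from $\pi$ are anchored, and so are averages of such families.

\subsection{Guesses From Crossing Walks}
An anchored family is \emph{$\delta$-productive} if $I(\alpha,\alpha)\ge\delta$, where $\alpha$ is either the subfamily of its true walks or the subfamily of its false walks.

\begin{lem}\label{sample}
Let $\nu$ be $\delta$-productive. Sample a walk $T$ from $\nu$ with probability proportional to its mass, and guess $T$ or $\neg T$ by a fair coin. With probability at least $\delta/8$, the guess is correct and has strength at least $\delta/4$.
\end{lem}
\begin{proof}
Negating all walks keeps a family anchored, so we may assume that $\alpha$ consists of the true walks. Say that $T$ \emph{reaches} $T'$ if some literal of $T'$ is reachable from a literal of $T$. By (A3), of two walks that meet, one reaches the other. So the pairs $(T,T')\in\alpha\times\alpha$ in which $T$ reaches $T'$ have mass at least $\delta/2$. Hence the true walks $T$ that reach a mass of at least $\delta/4$ have mass at least $\delta/4$. Each of them is a correct guess, and its strength is at least $\delta/4$ because $\nu$ is anchored.
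\end{proof}

\subsection{Boxes and Frames}
When Lemma~\ref{sample} does not apply, we look for a grid. A \emph{box} is a set $B$ of sites with four subsets, called its top, bottom, left and right \emph{sides}, and a drawing with the following properties.
\begin{itemize}
\item Every site of $B$ with a neighbor outside $B$ belongs to a side.
\item The graph $H[B]$ is drawn inside a square. Each site of a side is joined to the corresponding edge of the square by an extra curve, its \emph{leg}. The drawing has no crossings, and the legs end at distinct points other than the corners.
\end{itemize}
A \emph{row} is a walk within $B$ from the left side to the right side. A \emph{column} is a walk within $B$ from the top side to the bottom side. The \emph{track} of a row or column is the simple curve obtained by erasing the cycles from its sequence of sites and adding the two legs. A track cuts the square in two, and a walk within $B$ can pass between the parts only through a site of the track. In particular, every row meets every column.

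We construct boxes in two ways.
\begin{itemize}
\item[(B1)] Let $P_1,P_2,Q_1,Q_2$ be disjoint connected sets of sites, with an edge chosen between each $P_i$ and each $Q_j$. Contract the four sets. The chosen edges form a $4$-cycle, and the remaining sites in either region bounded by it form a box. Its top, bottom, left and right sides consist of the neighbors of $P_1$, $P_2$, $Q_1$ and $Q_2$, respectively. The edges to these sets serve as legs.
\item[(B2)] The sites strictly between two disjoint column tracks of a box form a box, called a \emph{slab}. It inherits its top and bottom sides, and its other sides consist of the neighbors of the two tracks. Two disjoint row tracks define a \emph{strip} in the same way.
\end{itemize}
If a slab contains a column, then every row of the original box has a subwalk that is a row of the slab. To find it, stop at the first visit to the right track and go back to the last visit to the left track. The part strictly between these visits is nonempty, since it must meet the column. The same holds with rows and columns exchanged.

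\begin{lem}\label{trim}
Let $\alpha,\beta$ be families of mass at most $1$ with $I(\alpha,\beta)\ge\epsilon>0$ and $I(\alpha,\alpha)\le\epsilon^3/6$. Then there are walks $P_1,P_2\in\alpha$ that do not meet, a subfamily $\alpha'$ of $\alpha$, and a family $\beta'$ obtained from a subfamily of $\beta$ by passing to subwalks, such that:
\begin{itemize}
\item no walk of $\alpha'$ or $\beta'$ meets $P_1$ or $P_2$;
\item every walk of $\beta'$ starts at a site adjacent to $P_1$ and ends at a site adjacent to $P_2$;
\item $I(\alpha',\beta')\ge\epsilon^3/12$.
\end{itemize}
\end{lem}
\begin{proof}
By convexity, the tuples $(Q,P_1,P_2,P_3)\in\beta\times\alpha^3$ in which $Q$ meets all three $P_i$ have mass at least $\epsilon^3$. Those in which, in addition, no two $P_i$ meet have mass at least $\epsilon^3/2$. In each such tuple we can order the $P_i$ so that $Q$ reaches $P_2$ last and, at its first visit to $P_2$, has visited $P_3$ more recently than $P_1$. So the tuples already in this order have mass at least $\epsilon^3/12$. Choose $P_1,P_2$ for which the corresponding pairs $(Q,P_3)$ have mass at least $\epsilon^3/12$.

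Let $\alpha'$ consist of the walks $P_3$ in these pairs. For each $Q$ in these pairs, put into $\beta'$ its part strictly between the first visit to $P_2$ and the last earlier visit to $P_1$. This part does not depend on $P_3$, and it meets every $P_3$ paired with $Q$.
\end{proof}

\begin{lem}\label{split}
Let $\beta$ be a family of columns of a box, with mass at least $a>0$ and $I(\beta,\beta)\le(a/(10k))^2$. Then $\beta$ has $k+1$ columns with disjoint tracks such that each of the $k$ slabs between consecutive tracks contains columns of $\beta$ of mass at least $a/(2k)$. The same holds for rows and strips.
\end{lem}
\begin{proof}
Put $b:=a/(10k)$. Discard every column that meets a mass greater than $b$. This discards a mass of at most $b$. Each remaining column has mass at most $b$, since it meets itself. Order the remaining columns by their top legs, breaking ties arbitrarily, and choose $Q_0,\dots,Q_k$ at the quantiles $0,1/k,\dots,1$ of their mass. The columns that come between $Q_{i-1}$ and $Q_i$ and meet neither have mass at least
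\[
(a-b)/k-2b-2b\ge a/(2k).
\]
The track of any one of them separates $Q_{i-1}$ from $Q_i$. So the chosen tracks are disjoint and appear from left to right, and these columns lie in the $i$-th slab.
\end{proof}

A \emph{frame of order $\mu$} consists of a box, eight disjoint row tracks, eight disjoint column tracks, and families $\rho_1,\dots,\rho_7,\sigma_1,\dots,\sigma_7$. Each family is drawn from $\pi$ and has mass $\mu$. The family $\rho_i$ consists of rows in the $i$-th strip from the top, and $\sigma_j$ consists of columns in the $j$-th slab from the left. We now fix the absolute constants
\begin{gather*}
\epsilon_0:=\frac1{8\cdot8001^2},\qquad\epsilon_1:=\frac{\epsilon_0^3}{12},\qquad\epsilon_2:=\frac{\epsilon_1^3}{24},\qquad K:=\Big\lceil\frac{3\cdot10^7}{\epsilon_2}\Big\rceil,\\
\mu:=\frac{\epsilon_2}{28K},\qquad\gamma:=\frac\mu{1000},\qquad\delta:=\frac{\gamma^2}{196}.
\end{gather*}
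They satisfy $920/K^2\le\gamma$.

\begin{lem}\label{frames}
In polynomial time, we can compute an anchored family $\nu_0$ and a list of frames of order $\mu$ with the following property. The list is either empty or consists of $K^2$ frames with pairwise disjoint boxes. If it is empty, then $\nu_0$ is $\delta$-productive.
\end{lem}
\begin{proof}
For every unordered pair of loops of $\pi$, possibly equal, choose a common site by Proposition~\ref{loopsmeet}, and mark the first visit to it on both loops. For a fixed loop $C$, a second loop sampled from $\pi$ gives a random marked position on $C$. Cut the sequence of positions of $C$ into at most $8001$ intervals, each of which is a single position or is marked with probability at most $1/4000$. For this, isolate the positions at the quantiles $i/4000$ for $1\le i\le4000$. Let $\nu_0$ consist of the resulting subwalks, each with mass $\pi(C)/8001$. It is an average of families drawn from $\pi$, so it is anchored.

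Suppose that $\nu_0$ is not $\delta$-productive, and let $\alpha$ and $\beta$ be its false and true subfamilies. A subwalk that is not pure uses an arc of $\partial S$ and is not a single position. So, for two independent loops, the marked subwalk of the first fails to be pure with probability at most $\kappa(S)/4000<1/4$. Both marked subwalks are therefore pure with probability at least $1/2$, and they always meet. This gives
\[
I(\alpha,\alpha)+2I(\alpha,\beta)+I(\beta,\beta)\ge4\epsilon_0 .
\]
The first and last terms are less than $\delta$, so $I(\alpha,\beta)\ge\epsilon_0$. The two upper bounds persist when we pass to subfamilies and subwalks, and $\delta$ is small enough for every use of Lemmas~\ref{trim} and~\ref{split} below.

Apply Lemma~\ref{trim} to $(\alpha,\beta)$, obtaining $P_1,P_2,\alpha',\beta'$. Apply it again to $(\beta',\alpha')$, obtaining $Q_1,Q_2\in\beta'$ and families $\beta'',\alpha''$ with $I(\alpha'',\beta'')\ge2\epsilon_2$. Construction (B1) applied to $P_1,P_2,Q_1,Q_2$ gives two boxes. Every walk of $\alpha''$ is a row of one of them, and every walk of $\beta''$ is a column of one of them. Walks that meet lie in the same box. Hence one box has rows of mass at least $\epsilon_2$ and columns of mass at least $\epsilon_2$.

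Split this box into $K$ slabs by Lemma~\ref{split}, and restrict the rows to each slab. Then split each slab into $K$ strips, and restrict its columns to each strip. We obtain $K^2$ disjoint boxes. In each of them, both the rows and the columns have mass at least $\epsilon_2/(2K)$. In each box, apply Lemma~\ref{split} with $k=7$ to the rows and, separately, to the columns. Every resulting strip or slab holds a mass of at least $\mu$. A loop $C$ contributes at most $\pi(C)$ to $\nu_0$ in total. So, for each of these strips, the loops having a subwalk that is a row in it have probability at least $\mu$, and likewise for the slabs. Choosing one subwalk per loop and scaling the masses down gives $K^2$ frames.

All these boxes and tracks are specified by a bounded number of subwalks of loops, four edges of $H$, and the choice of a region in (B1). There are polynomially many such specifications. For each one we can carry out the constructions and test the probabilities above in polynomial time, without knowing $S$. We return the first specification that passes, or the empty list if none does.
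\end{proof}

\subsection{Dealing With Polarized Frames}\label{sec:polar}
Consider a frame of order $\mu$ with box $B$. From now on, ``rows'' and ``columns'' refer to the members of its fourteen families. Let $\Lambda_B$ be the set of literals at sites of $B$. Let $\kappa_B(X)$ be the capacity of the arcs of $\partial X$ with both ends in $\Lambda_B$. The frame is \emph{cheap} if $\kappa_B(S)\le\gamma$. Among $K^2$ frames with disjoint boxes, at least one is cheap.

A cheap frame is \emph{polarized} if, apart from a mass of at most $2\gamma$ in each family, its rows are false and its columns are true. The \emph{transpose} of a frame exchanges rows and columns. The \emph{mirror} is obtained by transposing and negating all literals, so it has box $-B$ and row families $\neg\sigma_1,\dots,\neg\sigma_7$. Since $c$ and $\partial S$ are invariant under $e\mapsto\neg e$, the mirror of a polarized frame is polarized.

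\begin{prop}\label{polar}
Let $\nu_1$ be the average of the fourteen families of a cheap frame. Then $\nu_1$ is $\delta$-productive, or the frame is polarized, or its transpose is polarized.
\end{prop}
\begin{proof}
By (\ref{load}), all but a mass $\gamma$ of each family is pure. Suppose that $\nu_1$ is not $\delta$-productive. Every row meets every column. So the mass of the false rows times the mass of the false columns is less than $196\delta\le\gamma\mu$, and the same holds for true rows and true columns. If the false rows have mass at least $\mu$, then the false columns have mass less than $\gamma$. The true columns then have mass at least $\mu$, so the true rows have mass less than $\gamma$, and the frame is polarized. Otherwise the true rows have mass at least $\mu$, and the same argument shows that the transpose is polarized.
\end{proof}

For the rest of this subsection, the frame is polarized. We first compute a partial assignment that resembles $S$ on the rows and columns. For a closed set $X$, define
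\begin{align*}
\Psi(X):=\kappa_B(X)&+(\text{mass of the rows whose first literal is in }X)\\
&+(\text{mass of the columns whose first literal is not in }X).
\end{align*}

\begin{prop}\label{reference}
In polynomial time, we can compute a closed consistent set $Y$ with $\Psi(Y)+\Psi(Y^*)\le60\gamma$.
\end{prop}
\begin{proof}
For closed $X$, the indicator that $\ell\to\ell'$ enters $X$ is $1_X(\ell')-1_X(\ell)$. So on closed sets, $\Psi(X)+\Psi(X^*)$ is an affine function of $1_X$, and Theorem~\ref{closure}(a) finds a minimizer $X$. Then $X^*$ is a minimizer too. As in Proposition~\ref{fix}(b), so is $Y:=X\cap X^*$. Since $S^*=S$ and $\Psi(S)\le\gamma+14\cdot2\gamma$, the minimum is at most $58\gamma$.
\end{proof}

The corresponding function for the mirror is $X\mapsto\Psi(X^*)$. We can therefore use the same set $Y$ for the frame and its mirror, and we do so. The next lemma separates the rows of the even families from those of the odd families. The odd rows will serve as walls.

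\begin{lem}\label{walls}
In polynomial time, we can compute either a $\delta$-productive family or a set $U\subseteq\Lambda_B\cap\neg Y$ such that:
\begin{itemize}
\item[(U1)] no arc goes from $\Lambda_B\setminus U$ to $U$;
\item[(U2)] the arcs from $U$ to $\Lambda_B\setminus U$ have total capacity at most $90\gamma$;
\item[(U3)] for even $i$, all but a mass $90\gamma$ of the rows of $\rho_i$ are contained in $U$;
\item[(U4)] for odd $i$, all but a mass $30\gamma$ of the rows of $\rho_i$ have no literal in $U$.
\end{itemize}
\end{lem}
\begin{proof}
Form a network on $\Lambda_B$ in which each arc $e$ has infinite capacity forwards and capacity $c(e)$ backwards. Join a source to the first literal of every odd row, and join the first literal of every even row to a sink. The capacity of each such connection is the mass of its row.

Suppose first that the maximum flow is less than $30\gamma$. Let $X\subseteq\Lambda_B$ be the source side of a minimum cut. No arc goes from $X$ to $\Lambda_B\setminus X$. The cut consists of $\kappa_B(X)$, the mass of the odd rows starting outside $X$, and the mass of the even rows starting in $X$. These three terms sum to less than $30\gamma$. Put $U:=\Lambda_B\setminus(X\cup Y^*)$. Since $Y^*$ is closed and $\Psi(Y^*)\le60\gamma$, we get (U1) and (U2). An even row not contained in $U$ starts in $X$ or $Y^*$, or uses an arc entering one of them. An odd row with a literal in $U$ starts outside $X$ or uses an arc entering $X$. So (\ref{load}) gives (U3) and (U4).

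Otherwise, decompose a flow of value exactly $30\gamma$ into paths. We obtain weighted triples $(R,P,R')$, where $P$ leads within $\Lambda_B$ from the first literal of an odd row $R$ to the first literal of an even row $R'$. Let $\nu_2$ consist of the walks that traverse $R$ backwards and then follow $P$, each with one ninth of the mass of its triple. We show that $\nu_2$ is $\delta$-productive.

To see that it is anchored, let $X\subseteq\Lambda$ be any closed set. By (\ref{load}), the triples in which the loop of $R$ or of $R'$ uses an arc of $\partial X$ have mass at most $7\kappa(X)$. In every other triple, $X$ decides no literal of $R$ or $R'$. An undecided literal lies in exactly one of $X$ and $X^*$, whereas a decided literal lies in both or in neither. Both ends of $P$ are undecided. So if $P$ contains a decided literal, then at some step it leaves $X$ or $X^*$. It can leave a closed set only by traversing an entering arc backwards. Such triples have mass at most $\kappa(X)+\kappa(X^*)=2\kappa(X)$. The total is at most $9\kappa(X)$, as required.

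The triples in which $R$ or $R'$ is not false have mass at most $14\gamma$. If $R'$ is false and $P$ is not, then $P$ leaves $S$, and this happens for a mass of at most $\kappa_B(S)\le\gamma$. So the entirely false triples have mass at least $15\gamma$. There are twelve pairs $(i,j)$ with $i$ odd and $j$ even. For one of them, the false triples with $R\in\rho_i$ and $R'\in\rho_j$ have mass at least $\gamma$.

The walks of any two such triples $(R_1,P_1,R_1')$ and $(R_2,P_2,R_2')$ meet. Indeed, if $R_1$ and $R_2$ do not meet, then the track of one of them, say $R_2$, separates the other from the $j$-th strip. Hence $P_1$ meets $R_2$. Therefore the false subfamily $\alpha$ of $\nu_2$ satisfies $I(\alpha,\alpha)\ge(\gamma/9)^2\ge\delta$.
\end{proof}

Suppose now that Lemma~\ref{walls} returns a set $U$ for the frame and a set $U'$ for its mirror. A site is \emph{red} if it carries a literal of $S\cap U$. A \emph{gate} is a set $Z\subseteq B$ such that, for some even $i$, every row of $\rho_i$ visits $Z$. The gate is \emph{shielded} if no path of red sites in $H[B]$, including a path with one site, joins $Z$ to a side of the box. The same definitions apply to the mirror, with $U'$ in place of $U$.

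\begin{lem}\label{hex}
We can sample seven sets, each a gate of the frame or of its mirror, such that with probability at least $1/2$ one of them is shielded.
\end{lem}
\begin{proof}
Call a site $s\in B$ \emph{blue} if $-s$ is red for the mirror. A red site carries a literal of $S\setminus Y$, and a blue site carries a literal of $Y\setminus S$. No arc joins two such literals, because $S$ and $Y$ are closed. By (A3), no site is both red and blue.

Sample rows $R_i\in\rho_i$ for $i=1,3,5,7$ and columns $Q_j\in\sigma_j$ for $j=1,3,5$, with probabilities proportional to mass. By polarization and (U4), the following holds with probability at least $1-7\cdot32\gamma/\mu>1/2$: each $R_i$ is false and has no literal in $U$, and each $\neg Q_j$ is false and has no literal in $U'$. Assume this. By (U1) and the closedness of $S$, no arc joins a literal of $R_i$ to a literal of $S\cap U$. By (A3), no site of $R_i$ is red. In the same way, no site of $Q_j$ is blue.

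Let $h_i$ be the track of $R_i$, and let $v_j$ be the track of $Q_j$. We define the gates as follows.
\begin{itemize}
\item For $i=2,4,6$, let $Z_i$ consist of the sites of $v_3$ strictly between $h_{i-1}$ and $h_{i+1}$. Every row of $\rho_i$ visits $Z_i$.
\item For $i=3,5$, let $h_i^L$ be the part of $h_i$ from the left edge of the square to its first point on $v_3$. Let $Z_i^L$ consist of the sites of $h_i^L$ strictly between $v_1$ and $v_3$. Every column of $\sigma_2$ visits $Z_i^L$, so $-Z_i^L$ is a gate of the mirror.
\item For $i=3,5$, define the gate $-Z_i^R$ symmetrically, using the right edge, $v_5$ and $\sigma_4$.
\end{itemize}

Suppose that none of $Z_2,Z_4,Z_6$ is shielded. A red path from $Z_i$ stays strictly between $h_{i-1}$ and $h_{i+1}$, so the side it reaches is the left or the right one. Hence for some even $i<i'$, red paths from $Z_i$ and $Z_{i'}$ reach the same side. By symmetry, let it be the left side.

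Let $\Sigma$ be the closed part of the square to the left of $v_3$. Extend the two red paths by their legs, and follow them from the left edge until they first reach $v_3$. This gives curves $p$ and $p'$ in $\Sigma$. The curves $p$, $h_{i+1}^L$ and $p'$ are disjoint, join the left edge to $v_3$, and start in this order from the top. So within $\Sigma$, the curve $p$ separates $h_{i+1}^L$ from the top edge, and $p'$ separates it from the bottom edge.

A blue path from $Z_{i+1}^L$ stays strictly between $v_1$ and $v_3$. Thus it stays in $\Sigma$ and reaches neither the left nor the right side. It also avoids $p$ and $p'$, so it reaches neither the top nor the bottom side. Hence $-Z_{i+1}^L$ is shielded.
\end{proof}

The next lemma turns approximate knowledge of $S$ into an exact guess.

\begin{lem}\label{barrier}
Given a gate $Z$, we can compute in polynomial time a guess of strength at least $\mu/2$ that is correct whenever $Z$ is shielded.
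\end{lem}
\begin{proof}
Let $O$ be the set of literals of $U$ whose site belongs to no side. Every arc with an end in $O$ has both ends in $\Lambda_B$. Call a set $M\subseteq O$ \emph{admissible} if no arc goes from $M$ to $U\setminus M$. These are the closed sets of the digraph on $U$ after we delete the literals that can reach $U\setminus O$. By Theorem~\ref{closure}(a), we can compute the largest admissible set $M$ of maximum weight. Let $U_Z$ be the set of literals of $U$ at sites of $Z$. Our guess is
\[
F:=\neg(U_Z\setminus M).
\]

We first bound its strength. The empty set is admissible, so $w(M)\ge0$. By Lemma~\ref{packing}(i), $c(\partial M)$ is at most the capacity of the arcs leaving $M$. These arcs end in $\Lambda_B\setminus U$, so (U2) gives $c(\partial M)\le90\gamma$. Let $\rho_i$ be an even family all of whose rows visit $Z$. A row starts outside $O$. So a row that is contained in $U$ and has a literal in $M$ uses an arc of $\partial M$. By (U3) and (\ref{load}), the rows of $\rho_i$ contained in $U\setminus M$ have mass at least $\mu-180\gamma\ge\mu/2$. Each of them contains a literal of $\neg F$. Since $\rho_i$ is anchored, $F$ has strength at least $\mu/2$.

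Now let $Z$ be shielded. Let $\Pi$ be the union of those connected components of the subgraph induced by $S\cap U$ that contain a literal of $U_Z$. Then $\Pi\subseteq O$, and $\Pi$ is admissible because $S$ is closed. To prove that $F$ is correct, it suffices to show that $N:=\Pi\setminus M$ is empty.

Consider an arc $\ell\to\ell'$ with $\ell\in S$ and $\ell'\in N$. By (U1) we have $\ell\in U$, and so $\ell\in\Pi$. Also $\ell\notin M$, because $M$ is admissible. Thus
\begin{equation}\label{peel}
\text{no arc goes from }S\setminus N\text{ to }N.
\end{equation}
We claim that $S':=(S\setminus N)\cup\neg N$ is a solution. It decides every literal, and $S\setminus N$ is closed by (\ref{peel}). It remains to check an arc $\neg\ell'\to\ell$ with $\ell'\in N$. If $\ell\notin S$, then (\ref{peel}) applied to the arc $\neg\ell\to\ell'$ gives $\ell\in\neg N$. If $\ell\in S$, we use $N\subseteq\neg Y$. It gives $\neg\ell'\in Y$, hence $\ell\in Y$, and hence $\ell\notin N$. In both cases $\ell\in S'$, which proves the claim.

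Since $w(S')=w(S)-2w(N)$ and $S$ is optimal, we have $w(N)\ge0$. So the admissible set $M\cup\Pi$ has weight at least $w(M)$. By the choice of $M$, the set $N$ is empty.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}
We now combine the two kinds of guesses.

\begin{thm}\label{step}
There are an absolute constant $q>0$ and a randomized polynomial-time algorithm with the following property. Given a reduced system with positive gap, it outputs a guess $F$. For every optimal solution $S$, with probability at least $q$, we have $F\subseteq S$ and $F$ has strength at least $\delta/4$.
\end{thm}
\begin{proof}
Compute $c$ and $\pi$ by Lemma~\ref{packing}, and compute $\nu_0$ and the frames by Lemma~\ref{frames}. For each frame and each transpose, form the family $\nu_1$, compute $Y$ as in Proposition~\ref{reference}, and run Lemma~\ref{walls} on it and on its mirror. If both runs return sets, sample the seven gates of Lemma~\ref{hex} and compute their guesses by Lemma~\ref{barrier}. All these procedures run in polynomial time whether or not the frame is polarized. Next, sample a guess as in Lemma~\ref{sample} from $\nu_0$, from each $\nu_1$, and from each family returned by Lemma~\ref{walls}. We now have at most $1+20K^2$ guesses, and we output one of them uniformly at random.

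If one of the families is $\delta$-productive, its guess is as required with probability at least $\delta/8$. Otherwise, Lemma~\ref{frames} gives $K^2$ frames with disjoint boxes, and one of them is cheap. By Proposition~\ref{polar}, this frame or its transpose is polarized. For the polarized frame and its mirror, Lemma~\ref{walls} must return sets. By Lemmas~\ref{hex} and~\ref{barrier}, one of the seven guesses is as required with probability at least $1/2$. So we may take $q:=\delta/(8(1+20K^2))$. Simulating the bounded number of random choices by fair coins changes $q$ by at most a constant factor.
\end{proof}

\medskip\noindent{\scshape Proof of Theorem~\ref{main2}:}
Let $W':=\sum_\ell|w(\ell)|$, so that the initial gap is at most $W'$. A \emph{run} repeats the following round.
\begin{enumerate}
\item Reduce the system by Proposition~\ref{fix}(b).
\item Compute a function $f$ as in Theorem~\ref{closure}(b). A solution has weight $0$ exactly when no arc with $f>0$ enters it. The existence of such a solution is a 2-SAT problem. If one exists, it is optimal, and we return it together with the sets fixed so far.
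\item Otherwise the gap is positive. Draw a guess by Theorem~\ref{step}, and fix the set of literals reachable from it.
\end{enumerate}
Put $t:=\lceil(3680/\delta)\ln(W'+1)\rceil$. If a reachable set is inconsistent, or if more than $t$ guesses are needed, we stop and complete the sets fixed so far to an arbitrary solution.

Whatever happened earlier, Proposition~\ref{progress} and Theorem~\ref{step} show that, with probability at least $q$, a guess preserves an optimal solution and multiplies the gap by at most $1-\delta/3680$. After $t$ such guesses the gap is less than $1$, so it is $0$. Thus a run returns an optimal solution with probability at least $q^t\ge q(W'+1)^{-O(1)}$. We make $\lceil q^{-t}\rceil$ independent runs and keep the best solution. The failure probability is at most $1/e$.\quad$\Box$

\medskip\noindent{\scshape Proof of Theorem~\ref{main1}:}
Apply Theorem~\ref{main2} independently $n$ times to the system of Lemma~\ref{disks}, and keep the best clique. In the unweighted case, $W=n$.\quad$\Box$

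\medskip\noindent{\scshape Proof of Corollary~\ref{cor:list}:}
(a) Let $w_{\max}$ be the largest weight. Round all weights down to multiples of $\epsilon w_{\max}/n$, and drop the disks of weight $0$. A clique loses at most $\epsilon w_{\max}$, and the optimum is at least $w_{\max}$. After scaling, Theorem~\ref{main1} applies with $W\le n^2/\epsilon$.

(b) Decide for the disks one at a time whether to include them. Enter a branch only if the included disks form a clique that undecided disks can extend to size at least $k$. Each test is a maximum clique computation among their undecided common neighbors. The full search tree has fewer than $2^{n+1}$ nodes, so by repetition we can make all tests correct with probability at least $1-2^{-n}$. Then every branch entered leads to an output, and there are $O(n)$ tests between consecutive outputs.\quad$\Box$

\section{Conclusions}
We asked whether a maximum clique of a disk graph can be found in polynomial time although the maximal cliques are too many to list. It can, given the disks and random bits, in both the Euclidean and the hyperbolic plane. The shape of the disks is used only in Lemma~\ref{disks}, and the rest of the proof applies to every antipodal system.

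Several questions remain. We do not know how to derandomize the sampling in Lemma~\ref{sample}, how to work from the graph alone, or how to solve the problem exactly for weights written in binary. An algorithm with a small exponent would need further ideas. Finally, unit balls in $\mathbb R^3$ obey the same odd cycle theorem as disks \cite{bonamy}, but we have not been able to encode them as antipodal systems.

\end{document}
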